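\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[authoryear,round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Bernstein--von Mises theorem for sparse generalized\\
linear models with arbitrarily weak signals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when a coefficient of a sparse generalized linear model admits a
Bernstein--von Mises theorem that is uniform over $s$-sparse nuisance vectors,
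with no minimum-signal condition. The $p$ nuisance covariates are Gaussian with
unknown covariance, and the regression of the target covariate on them is known.
If $s\log p=o(n^{1/2})$, an outcome-independent spike-and-slab posterior has the
classical efficient limit. For $n^{1/2}\ll s\log p\ll n$, the answer depends on
the link. With identity and logarithmic links the classical limit persists. With
the probit link, root-$n$ inference is impossible. With the logit link, root-$n$
inference is possible, but the efficiency bound jumps to an explicit larger
value and ordinary credible intervals have worst-case coverage tending to zero.
One extra link parameter restores the theorem, with the new optimal variance.
Full posteriors attain these limits for $s\log p=o(n^{3/4})$, and a two-stage
posterior attains them for $s\log p=o(n)$.
\end{abstract}

\section{Introduction}

A Bernstein--von Mises (BvM) theorem states that a posterior is close to a
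Gaussian law around an efficient estimator, so that credible intervals are also
confidence intervals. In regression with $n$ observations, $p$ covariates and
$s$ nonzero coefficients, such a theorem is usually reached by first recovering
the support. This needs every nonzero coefficient to exceed the detection level
$(\log p/n)^{1/2}$. The condition cannot be checked from the data, and oracle
approximations are unreliable when it fails \citep{leeb}. One would like a
theorem that holds for sparse vectors whatever the sizes of their entries.

For generalized linear models (GLMs), \citet{lilu} prove an oracle BvM theorem
under outcome-independent spike-and-slab priors, following the empirical-prior
analyses of \citet{tang} and \citet{lee}. These results assume separated
signals, and Li and Lu leave weak signals and uniform inference open. More is
known in the linear model. There \citet{csv} approximate the posterior by a
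Gaussian mixture, and \citet{yang} obtains a BvM theorem for one coordinate
when $s\log p=o(n^{1/2})$; see also \citet{hahn} and \citet{clrt}.

The same condition appears in frequentist inference for GLMs \citep{vdg}. It is
necessary for unknown designs in linear regression \citep{caiguo}, and
\citet{cgm} give intervals and lower bounds for binary responses, treating both
unknown and known design distributions. In the linear model, a known Gaussian
design removes this square-root barrier \citep{jm,bz}. Exact asymptotics for
GLMs are available when $p$ is proportional to $n$ \citep{surcandes,saenz}. To
our knowledge, neither a uniform BvM theorem nor a sharp efficiency bound has
been obtained for sparse nonlinear GLMs with $n^{1/2}\ll s\log p\ll n$.

We supply both, for Gaussian nuisance covariates and the six models considered
by Li and Lu. Below the barrier all six have the classical limit. Above it they
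split into three classes, according to whether the function $\kappa=\mu''/\mu'$
of the inverse link $\mu$ is constant, linear or nonlinear. The classical
variance is attainable in the first class. No root-$n$ estimator exists in the
second, even with a completely known design. The third class, represented by
logistic regression, has a larger finite efficiency bound. We construct
posteriors that attain the bound whenever it is finite.
Table~\ref{tab:comparison} gives a comparison with earlier work.

\begin{table}[t]
\centering\footnotesize
\caption{Conditions for inference on a coefficient in sparse regression.}
\label{tab:comparison}
\begin{tabular}{@{}lllll@{}}
\toprule
Work & model & weak signals & sparsity & conclusion\\
\midrule
\citet{lilu} & GLM & excluded & $s^2\log p=o(n)$ & oracle BvM\\
\citet{yang} & linear & allowed & $s\log p=o(n^{1/2})$ & marginal BvM\\
\citet{vdg} & GLM & allowed & $s\log p=o(n^{1/2})$ & intervals\\
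\citet{jm} & linear & allowed & $s(\log p)^2=o(n)$ & intervals\\
This paper, full posterior & GLM & allowed & $s\log p=o(n^{3/4})$ & marginal BvM\\
This paper, two stages & GLM & allowed & $s\log p=o(n)$ & marginal BvM\\
\bottomrule
\end{tabular}

\smallskip
\parbox{.93\textwidth}{\scriptsize Design assumptions differ between rows. The
first row is the logistic benchmark of that paper, and the last three use
knowledge of the design. The last two exclude the probit link, for which
Theorem~\ref{thm:lower} rules out such results.}
\end{table}

The mechanism is that undetectable signals act together as a Gaussian random
effect, with variance up to order $s\log p/n$. Above the barrier this variance
is an additional nuisance parameter. Several ingredients come from earlier work.
The effect of omitted covariates on different links was studied by \citet{gail}
and \citet{neuhaus}, and \citet{robins} exploit a known treatment model under
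the identity link. The score for a small random effect appears in \citet{cox},
link parameters in \citet{pregibon}, and higher-order orthogonality in
\citet{mackey}. Our lower bound uses a mixture calculation as in \citet{itv}.
Our analysis of the full posterior uses the cavity method \citep{talagrand}. It
shows that the posterior does not overfit in the direction that matters, so no
sample splitting is needed.

\section{Model and prior}
\label{sec:model}

The data $D$ consist of $n$ independent copies of $O=(A,W,Y)$, with $A\in\R$ and
$W\in\R^p$. Given the covariates, $Y$ has a density $f(y\mid\eta)$ from a
one-parameter exponential family with known dispersion and mean $\mu(\eta)$,
where
\[
\eta=c+\theta A+W^\top\delta .
\]
The target is $\theta$. Put $l(\eta,y)=\log f(y\mid\eta)$, and let primes denote
derivatives in $\eta$. With $w(\eta)=\E_\eta(l')^2$, we have
$l'=w(y-\mu)/\mu'$. Define
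\[
\kappa(\eta)=\mu''(\eta)/\mu'(\eta).
\]
We write $|\cdot|$ for Euclidean and operator norms, and mark true values by a
superscript $0$. Throughout, $\log n=O(\log p)$ and $R>2$ is fixed.

Let $A=W^\top\gamma+Z$, where $\gamma$ is known. As in \citet{hahn}, rewrite the
predictor as
\[
\eta=c+\theta Z+W^\top\beta,\qquad \beta=\delta+\theta\gamma .
\]
Put $\beta=a\omega$ with $a>0$ and $|\omega|=1$. Under the prior, $(\theta,c,a)$
has a fixed continuous positive density on $[-R,R]^2\times[R^{-1},R]$.
Independently, $\omega$ has a law $\Pi_n^\circ$ that does not depend on the
data. We call the resulting posterior the \emph{ordinary posterior}.

The main example of $\Pi_n^\circ$ is the \emph{spike-and-slab prior}. Its support
$S$ has a size drawn from a law $\pi_p$ on $\{1,\ldots,p\}$ and is uniform given
that size. Given $S$, the vector $\omega$ is uniform on the unit sphere of the
span of $\gamma$ and $\{e_j:j\in S\}$. For $\gamma=0$ this is a spike-and-slab
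prior with a spherically symmetric slab.

For logistic regression, $\kappa(\eta)=-\tanh(\eta/2)$. In that model we also use
the \emph{augmented posterior}, whose likelihood has $\eta$ replaced by
\begin{equation}\label{eq:augmented}
\zeta=\eta+v\kappa(\eta)/2 ,
\end{equation}
with an independent uniform prior on $v\in[-1,1]$. The data still come from the
logistic model, so $v^0=0$.

Put $U=W^\top\beta^0$, and evaluate $w$, $\kappa$ and $l'$ at the true predictor
$\eta^0$. Define
\[
x=(Z,1,U)^\top,\quad F=\E(wxx^\top),\quad V=(F^{-1})_{11},\quad
\psi=e_1^\top F^{-1}x\,l',\quad
\widehat\theta=\theta^0+\frac1n\sum_{i=1}^n\psi_i .
\]
For logistic regression, define $F_*,V_*,\psi_*$ and $\widehat\theta_*$ in the
same way from
\[
x_*=(Z,1,U,\kappa/2)^\top .
\]
Under Assumption~\ref{ass:design} below, the part of $W$ orthogonal to $U$ is
independent of $(Z,U)$. Hence $V$ is the classical information bound for
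$\theta$ in the model with all $p$ covariates.

\section{Assumptions}

\subsection{Design and likelihood}

\begin{assumption}[Design]\label{ass:design}
$W\sim\cN_p(0,\Sigma)$, where the eigenvalues of $\Sigma$ lie in $[R^{-1},R]$.
The residual $Z$ is independent of $W$ and has a fixed sub-Gaussian law with
mean zero and positive variance.
\end{assumption}

Neither $\Sigma$ nor the law of $Z$ needs to be known. The assumption covers a
randomized treatment, for which $\gamma=0$. It also covers any coordinate of a
Gaussian design with known covariance, with no sparsity condition on $\gamma$.
Remark~\ref{rem:gamma} allows $\gamma$ to be estimated.

\begin{assumption}[Likelihood]\label{ass:likelihood}
The function $\mu$ is smooth with $\mu'>0$. For $1\le j\le5$ and every $q\ge1$,
\[
|l^{(j)}(\eta,y)|\le C(1+|y|)e^{C|\eta|},\qquad
\E_\eta|Y|^q\le C_qe^{C_q|\eta|}.
\]
\end{assumption}

\subsection{Parameter and prior}

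\begin{assumption}[Parameter range]\label{ass:range}
$|\theta^0|\le R/2$, $|c^0|\le R/2$ and $2/R\le|\beta^0|\le R/2$.
\end{assumption}

Only the total nuisance signal is bounded below. Individual entries of
$\delta^0$, and $\theta^0$ itself, may be zero or arbitrarily small. Let
$\Theta_n(s)$ be the set of parameters satisfying Assumption~\ref{ass:range} for
which $\delta^0$ has at most $s$ nonzero entries.

\begin{assumption}[Prior rate]\label{ass:prior}
For a sequence $\epsilon_n\to0$ with $n\epsilon_n^2\ge\log n$,
\[
\Pi_n^\circ(|\omega-\omega^0|\le\epsilon_n)\ge e^{-n\epsilon_n^2}.
\]
For every $K>0$ there are a constant $C_K$ and sets of $\Pi_n^\circ$-probability
at least $1-e^{-Kn\epsilon_n^2}$ that can be covered by
$\exp(C_Kn\epsilon_n^2)$ balls of radius $\epsilon_n$.
\end{assumption}

These are the usual conditions for posterior contraction. By
Proposition~\ref{prop:slab}, the spike-and-slab prior satisfies them on
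$\Theta_n(s)$ with $\epsilon_n^2\asymp s\log p/n$, without knowledge of $s$.

\section{Bernstein--von Mises theorem}

All limits in this section hold along every sequence of parameters and designs
that satisfies the assumptions with fixed constants. They are therefore uniform.

\begin{theorem}[Bernstein--von Mises]\label{thm:bvm}
Let Assumptions~\ref{ass:design}--\ref{ass:prior} hold.
\begin{itemize}
\item[\textnormal{(a)}] If $n\epsilon_n^4\to0$, the ordinary posterior satisfies
\begin{equation}\label{eq:bvm}
\big\|\Pi(\theta\in\cdot\mid D)-\cN(\widehat\theta,V/n)\big\|_{\TV}
\longrightarrow0\quad\text{in probability}.
\end{equation}
\item[\textnormal{(b)}] If $\kappa$ is constant, \eqref{eq:bvm} holds whenever
$n\epsilon_n^8\to0$.
\item[\textnormal{(c)}] In logistic regression, whenever $n\epsilon_n^8\to0$, the
augmented posterior satisfies
\begin{equation}\label{eq:bvmstar}
\big\|\Pi(\theta\in\cdot\mid D)-\cN(\widehat\theta_*,V_*/n)\big\|_{\TV}
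\longrightarrow0\quad\text{in probability}.
\end{equation}
\end{itemize}
\end{theorem}

For the spike-and-slab prior, part (a) requires $s\log p=o(n^{1/2})$, and parts
(b) and (c) require $s\log p=o(n^{3/4})$. For general priors, (b) and (c) replace
the familiar nuisance rate $o(n^{-1/4})$ by $o(n^{-1/8})$.

\subsection{Contraction}

For every link, the target is estimated faster than the nuisance vector.

\begin{proposition}[Marginal contraction]\label{prop:contraction}
Let Assumptions~\ref{ass:design}--\ref{ass:prior} hold with
$\epsilon_n\le n^{-\iota}$ for some $\iota>0$. For every $M_n\to\infty$, the
ordinary posterior probability of
$|\theta-\theta^0|>M_n(n^{-1/2}+\epsilon_n^2)$ tends to zero in probability.
\end{proposition}

\subsection{Nearly linear sparsity}
\label{sec:twostage}

Let $N_0$ be standard normal, and put
$\mu_v(\eta)=\E\mu(\eta+v^{1/2}N_0)$ for $v\ge0$. For logistic regression define
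\begin{equation}\label{eq:exactlink}
\zeta(\eta,v)=\operatorname{logit}\mu_v(\eta),\qquad v\ge0,
\end{equation}
and extend $\zeta$ to $v<0$ by its cubic Taylor polynomial at $v=0$. To first
order in $v$ this is \eqref{eq:augmented}. If $\kappa$ is constant, put
$\zeta=\eta$ and omit $v$.

Suppose $s\log p=o(n)$. Choose $m=o(n)$ such that
$\tilde\epsilon=(s\log p/m)^{1/2}\to0$. Draw
$(\tilde\theta,\tilde c,\tilde a,\tilde\omega)$ from the ordinary spike-and-slab
posterior of the first $m$ observations. Give $(\theta,c,a,v)$ the uniform prior
on the ball of radius $\tilde\epsilon^{1/2}$ around
$(\tilde\theta,\tilde c,\tilde a,0)$. Update this prior with the remaining
observations, using the predictor $\zeta(c+\theta Z+aW^\top\tilde\omega,v)$. We
call the result the \emph{two-stage posterior}.

\begin{theorem}[Two-stage posterior]\label{thm:twostage}
Let Assumptions~\ref{ass:design} and \ref{ass:likelihood} hold, let $\pi_p$
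satisfy \eqref{eq:size} below, and suppose $s\log p=o(n)$. Uniformly over
$\Theta_n(s)$, the two-stage posterior satisfies \eqref{eq:bvm} if $\kappa$ is
constant, and \eqref{eq:bvmstar} in logistic regression.
\end{theorem}

\begin{remark}[Unknown $\gamma$]\label{rem:gamma}
Let $Z$ be Gaussian and $|\gamma|\le R$. Suppose the first $m$ observations
yield estimates $(\tilde\theta,\tilde c,\tilde\delta)$ with error
$O_P(\tilde\epsilon)$, and $\tilde\gamma$ with error $O_P(\tilde\epsilon')$. Use
$A-W^\top\tilde\gamma$ in place of $Z$, and put
$\tilde a\tilde\omega=\tilde\delta+\tilde\theta\tilde\gamma$. Then
Theorem~\ref{thm:twostage} remains true if
$n^{1/2}\tilde\epsilon\tilde\epsilon'\to0$. At the usual rate for an
$s_\gamma$-sparse $\gamma$, a suitable $m$ exists when
$ss_\gamma(\log p)^2=o(n)$.
\end{remark}

\subsection{Inferential consequences}

\begin{corollary}[Uniform coverage]\label{cor:coverage}
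In each case of Theorems~\ref{thm:bvm} and \ref{thm:twostage}, the equal-tailed
$(1-\alpha)$ credible interval for $\theta$ has coverage tending to $1-\alpha$
uniformly. Its length is $2z_{1-\alpha/2}(V/n)^{1/2}\{1+o_P(1)\}$, and the
standardized posterior median $(n/V)^{1/2}(\bar\theta_n-\theta^0)$ is
asymptotically standard normal. Under \eqref{eq:bvmstar}, $V_*$ replaces $V$.
\end{corollary}

\section{Efficiency bound}

We next show that $V_*$ cannot be improved. Its excess over $V$ has a simple
form. Let $k_0+k_1\eta^0$ minimize $\E[w\{\kappa(\eta^0)-k_0-k_1\eta^0\}^2]$,
and let $d_\kappa$ be the minimum.

\begin{proposition}[Variance inflation]\label{prop:variance}
Let $Z$ be Gaussian. For the logit and probit links, $k_1<0$ and
$\E(\psi l'\kappa)=k_1\theta^0$. For the logit link, $d_\kappa>0$ and
\[
V_*=V+(k_1\theta^0)^2/d_\kappa .
\]
\end{proposition}

Thus $V_*>V$ exactly when $\theta^0\ne0$. For the probit link,
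$\kappa(\eta)=-\eta$ and $d_\kappa=0$, which corresponds to an infinite bound.

For the lower bounds take $\gamma=0$ and $\Sigma=\mathrm I_p$, and treat the law
of the design as known. Fix a point $(\theta^0,c^0,a^0e_1)$ satisfying the
inequalities of Assumption~\ref{ass:range} strictly. Let $\Theta_n^{\rm loc}$ be
the part of $\Theta_n(s)$ within distance $(s\log p/n)^{1/2}$ of this point.

\begin{theorem}[Local minimax bounds]\label{thm:lower}
Let Assumption~\ref{ass:design} hold. Suppose $2\le s\le p^{1/2-\iota}$ for some
$\iota>0$, and $n^{1/2}\ll s\log p\ll n$. Let $\bar\theta_n$ be any estimator.
\begin{itemize}
\item[\textnormal{(a)}] In logistic regression, for every $t>0$,
\[
\liminf_{n\to\infty}\ \sup_{\Theta_n^{\rm loc}}
P\big(n^{1/2}|\bar\theta_n-\theta|>t\big)\ge2\Phi\big(-tV_*^{-1/2}\big).
\]
\item[\textnormal{(b)}] In probit regression,
\[
\liminf_{n\to\infty}\ \sup_{\Theta_n^{\rm loc}}
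P\Big(|\bar\theta_n-\theta|\ge\frac{\iota|\theta^0|}{12}\,\frac{s\log p}n\Big)
\ge\frac12 .
\]
\end{itemize}
\end{theorem}

By Corollary~\ref{cor:coverage}, the posterior median attains the bound in (a).
By Proposition~\ref{prop:contraction}, the rate in (b) is attained when
$\theta^0\ne0$ and $s\log p\le n^{1-\iota}$. The next result shows that
Theorem~\ref{thm:bvm}(a) does not extend past the barrier for binary responses.

\begin{corollary}[Failure of ordinary intervals]\label{cor:failure}
In Theorem~\ref{thm:lower}, let $Z$ be Gaussian, $\theta^0\ne0$ and
$\log p=o(n^{1/2})$. Use the spike-and-slab prior with \eqref{eq:size}. For both
links, the infimum over $\Theta_n^{\rm loc}$ of the coverage of the ordinary
equal-tailed credible interval tends to zero.
\end{corollary}

\section{Examples}

\subsection{Spike-and-slab priors}

\begin{proposition}[Prior verification]\label{prop:slab}
Suppose that, for fixed positive $c_\pm$ and $a_\pm$,
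\begin{equation}\label{eq:size}
c_-p^{-a_-}\le\pi_p(j)/\pi_p(j-1)\le c_+p^{-a_+},\qquad 2\le j\le p .
\end{equation}
If $s\ge1$ and $s\log p=o(n)$, the spike-and-slab prior satisfies
Assumption~\ref{ass:prior} on $\Theta_n(s)$ with $\epsilon_n^2=Cs\log p/n$.
\end{proposition}

\subsection{Six generalized linear models}

\begin{proposition}[Likelihood verification]\label{prop:models}
Every model in Table~\ref{tab:models} satisfies Assumption~\ref{ass:likelihood}.
\end{proposition}

The table collects the conclusions. No bound on the individual linear predictors
is imposed.

\begin{table}[h]
\centering\footnotesize
\caption{Optimal uniform asymptotic variance for $\theta$, when $\theta^0\ne0$.}
\label{tab:models}
\begin{tabular}{@{}llll@{}}
\toprule
Model & $\kappa(\eta)$ & $s\log p\ll n^{1/2}$ & $n^{1/2}\ll s\log p\ll n$\\
\midrule
Gaussian & $0$ & $V$ & $V$\\
Poisson, Gamma, negative binomial (log link) & $1$ & $V$ & $V$\\
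Logistic & $-\tanh(\eta/2)$ & $V$ & $V_*$\\
Probit & $-\eta$ & $V$ & no root-$n$ rate\\
\bottomrule
\end{tabular}

\smallskip
\parbox{.88\textwidth}{\scriptsize Optimality refers to the design and sparsity
range of Theorem~\ref{thm:lower}. The entries $V$ are the parametric bound in
the submodel with known $\omega$. Dispersions and the negative-binomial size are
fixed and known.}
\end{table}

\section{Discussion}

The results concern one coefficient and Gaussian nuisance covariates. They do not
contain the joint, fixed-design theorem of \citet{lilu}. Gaussianity is what
reduces the undetected signals to a single variance parameter. The value $V_*$
is a worst-case price, and it can be large because the logit link is close to
the probit link.

For $s\log p$ between $n^{3/4}$ and $n$ we have proved the BvM theorem only for
the two-stage posterior. Whether the full spike-and-slab posterior has the same
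limit there is open. Non-Gaussian designs and the critical window
$s\log p\asymp n^{1/2}$ are also not treated.

\appendix
\numberwithin{equation}{section}
\section*{Supplementary material}

\section{Roadmap and notation}
\label{sec:notation}

Section~\ref{sec:tools} localizes the posterior and proves the decoupling lemma.
Section~\ref{sec:upper} proves the BvM theorems, Section~\ref{sec:lower} the
lower bounds, and Section~\ref{sec:verify} verifies the assumptions.

In Sections~\ref{sec:tools} and \ref{sec:full} the two full posteriors are
treated together. For the ordinary posterior, $\zeta=\eta$ and $v$ is omitted.
For the augmented posterior, $\zeta$ is given by \eqref{eq:augmented}, and
$x,F,V,\psi,\widehat\theta$ denote their starred versions.

Write $\vartheta=(\theta,c,\beta,v)$, and let $P_\vartheta$ be the law of $O$
under which $Y$ has predictor $\zeta$. Let $\E$ and $\|\cdot\|_q$ refer to the
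true law $P_0$, and put $\Lambda_\vartheta=f(Y\mid\zeta)/f(Y\mid\eta^0)$. For a
function of $(D,\vartheta)$, the symbols $O_P$ and $o_P$ refer to the joint law
of the data and a posterior draw. Constants do not depend on $n$, $p$ or the
true parameter.

On the support of the prior, $\eta$ and $\zeta$ are uniformly sub-Gaussian, and
all derivatives of $\tanh$ are bounded. Assumption~\ref{ass:likelihood} and
H\"older's inequality therefore give uniformly bounded moments of every order for
the log-likelihood derivatives used below. The same holds for their suprema over
the segments in Taylor's formula. In particular, since $\E(l'\mid Z,W)=0$,
\begin{equation}\label{eq:moments}
(\E+\E_\vartheta)|\log\Lambda_\vartheta|^q\le C_q|\vartheta-\vartheta^0|^q,
\qquad
-\E\log\Lambda_\vartheta\le C|\vartheta-\vartheta^0|^2 .
\end{equation}

\section{Posterior localization and decoupling}
\label{sec:tools}

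\begin{lemma}[Localization]\label{lem:local}
Under Assumptions~\ref{ass:design}--\ref{ass:prior}, the eigenvalues of $F$ are
bounded above and away from zero, and
$|\vartheta-\vartheta^0|=O_P(\epsilon_n)$.
\end{lemma}

\begin{proof}
The matrix $F$ is a continuous function of $(\theta^0,c^0,\Var U)$, which ranges
over a compact set. It is nonsingular because $Z$ and $U$ are independent and
nondegenerate and, in the augmented case, $\kappa(\eta^0)$ is a bounded
nonconstant function of $U$ for fixed $Z$.

In the augmented case, the $L^2$ projection of $\kappa(\eta)$ on affine functions
of $(Z,W)$ depends only on $(Z,W^\top\beta)$. By the same compactness argument,
its residual has norm bounded below on the support of the prior. As
$\zeta-\eta^0=(\eta-\eta^0)+v\kappa(\eta)/2$, we get
$|v|\le C\|\zeta-\eta^0\|_2$. It follows, in both cases, that
\[
|\vartheta-\vartheta^0|\le C\|\zeta-\eta^0\|_2,\qquad
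\|\zeta-\eta^0\|_4\le C|\vartheta-\vartheta^0| .
\]
By the Cauchy--Schwarz inequality, there is a fixed $K$ such that the event
$|\zeta|\vee|\eta^0|\le K$ carries at least half of $\E(\zeta-\eta^0)^2$. On this
event the Hellinger distance between the conditional laws of $Y$ is at least
$C^{-1}|\zeta-\eta^0|$, because the family is identifiable with continuous
positive information. Hence the Hellinger distance $d_H$ satisfies
$d_H(P_\vartheta,P_0)\ge C^{-1}|\vartheta-\vartheta^0|$. The moment bounds also
give $d_H(P_\vartheta,P_{\vartheta'})\le C|\vartheta-\vartheta'|$.

We use Theorem~8.9 of \citet{gvdv}, whose proof is uniform in $P_0$. It gives
Hellinger contraction at rate $\rho_n$ under the following conditions, for some
$\bar\rho_n\le\rho_n$ with $n\bar\rho_n^2\to\infty$. First, the set on which
$-\E\log\Lambda_\vartheta$ and $\E\log^2\Lambda_\vartheta$ are at most
$\bar\rho_n^2$ has prior mass at least $e^{-n\bar\rho_n^2}$. Second, a set of
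prior mass at least $1-e^{-5n\bar\rho_n^2}$ has Hellinger entropy at most
$n\rho_n^2$ at a fixed fraction of $\rho_n$. By \eqref{eq:moments} and
Assumption~\ref{ass:prior}, both hold with large multiples of $\epsilon_n$. The
parameters other than $\omega$ contribute only $O(\log n)$ to the exponents.
\end{proof}

A uniform empirical-process bound would not pass the square-root barrier. The
next lemma replaces it. Define the clipped likelihood ratio by
\[
1+g_\vartheta=\exp\{(-1)\vee(\log\Lambda_\vartheta\wedge1)\}\in[e^{-1},e].
\]

\begin{lemma}[Decoupling]\label{lem:decouple}
Let $\epsilon\le n^{-\iota}$ for some $\iota>0$. Let
$\cB\subseteq\{|\vartheta-\vartheta^0|\le C\epsilon\}$ be a deterministic set
whose posterior probability tends to one in probability. Let $r_\vartheta(O)$,
$\vartheta\in\cB$, be jointly measurable.
\begin{itemize}
\item[\textnormal{(i)}] If $\sup_{\cB}\E|r_\vartheta|\le C$, then
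$n^{-1}\sum_ir_\vartheta(O_i)=O_P(1)$.
\item[\textnormal{(ii)}] Suppose $\sup_{\cB}\|r_\vartheta\|_q\le C_q\epsilon$ for
every $q$ and, for all $\vartheta,\vartheta',\vartheta''\in\cB$,
\begin{equation}\label{eq:three}
|\E r_\vartheta|+|\E(r_\vartheta g_{\vartheta'})|
+|\E(r_\vartheta g_{\vartheta'}g_{\vartheta''})|\le\rho .
\end{equation}
Then $n^{-1}\sum_ir_\vartheta(O_i)=O_P(\epsilon n^{-1/2}+\rho+\epsilon^4)$.
\end{itemize}
\end{lemma}

\begin{proof}
Restrict the prior to $\cB$, which changes the posterior by $o_P(1)$ in total
variation. We first show that each $\Lambda_\vartheta(O_i)$ may be replaced by
$1+g_\vartheta(O_i)$. Put
$\mathcal E_i=\{\vartheta:|\log\Lambda_\vartheta(O_i)|>1\}$, and let $\Pi_{-i}$
be the posterior without observation $i$, which is independent of $O_i$. Then
\[
\Pi(\mathcal E_i\mid D)
=\frac{\int_{\mathcal E_i}\Lambda_\vartheta(O_i)\,d\Pi_{-i}}
{\int\Lambda_\vartheta(O_i)\,d\Pi_{-i}} .
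\]
The numerator has mean at most
$\sup_{\cB}P_\vartheta(|\log\Lambda_\vartheta|>1)\le C_q\epsilon^q$. By Jensen's
inequality the denominator is at least
$\exp\{-\int|\log\Lambda_\vartheta(O_i)|\,d\Pi_{-i}\}$. By \eqref{eq:moments}
this is at least $e^{-1}$ outside an event of probability $C_q\epsilon^q$. Thus
$\E\Pi(\mathcal E_i\mid D)\le C_q\epsilon^q$.

Let $\langle\cdot\rangle$ denote the mean under the clipped posterior, whose
density with respect to the restricted prior is proportional to
$\prod_i\{1+g_\vartheta(O_i)\}$. Removing one factor changes this probability
density by a factor of at most $e^2$. So for every nonnegative function $\varphi$,
\begin{equation}\label{eq:loo}
\E\langle\varphi_\vartheta(O_i)\rangle\le e^2\sup_{\cB}\E\varphi_\vartheta(O).
\end{equation}
In particular, $\mathcal E_i$ has expected clipped mass at most $C_q\epsilon^q$.
Choose $q$ with $n\epsilon^q\to0$. Both posteriors then give mass $o_P(1)$ to
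$\bigcup_i\mathcal E_i$, and their unnormalized densities agree elsewhere. Their
total-variation distance is thus $o_P(1)$, and it suffices to treat the clipped
posterior. Part (i) now follows from \eqref{eq:loo}.

For (ii), write $r_i=r_\vartheta(O_i)$ and $g_i=g_\vartheta(O_i)$. By
exchangeability and \eqref{eq:loo},
\[
\E\Big\langle\Big(n^{-1}\sum_ir_i\Big)^2\Big\rangle
\le C\epsilon^2/n+|\E\langle r_1r_2\rangle| .
\]
Let $\langle\cdot\rangle_0$ be the clipped posterior mean without the first two
observations. Put $J=\langle g_1+g_2+g_1g_2\rangle_0$, so that $1+J\ge e^{-2}$.
By \eqref{eq:moments}, $\|g_\vartheta\|_q\le C_q\epsilon$ on $\cB$, and hence
$\|J\|_q\le C_q\epsilon$. We have
\[
\langle r_1r_2\rangle
=\langle r_1r_2(1+g_1)(1+g_2)\rangle_0
\Big\{\sum_{j=0}^5(-J)^j+\frac{J^6}{1+J}\Big\}.
\]
The last term contributes $O(\epsilon^8)$ in mean, by H\"older's inequality. In
the other terms, represent the products of means by independent draws
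$\vartheta_0,\ldots,\vartheta_5$ from the leave-two-out law. Multiplying out
gives a bounded number of terms of the form
\[
\Big\{r_{\vartheta_0}(O_1)\prod_{j\in I}g_{\vartheta_j}(O_1)\Big\}
\Big\{r_{\vartheta_0}(O_2)\prod_{j\in I'}g_{\vartheta_j}(O_2)\Big\},
\qquad I,I'\subseteq\{0,\ldots,5\}.
\]
The observations $O_1$ and $O_2$ are independent of each other and of the draws,
so the mean over them factorizes. A factor with at most two terms $g$ is bounded
by $\rho$, by \eqref{eq:three}. A factor with at least three is $O(\epsilon^4)$,
by H\"older's inequality. Therefore
$|\E\langle r_1r_2\rangle|\le C(\rho^2+\epsilon^8)$, and Markov's inequality
gives (ii).
\end{proof}

\section{Gaussian approximation and inferential consequences}
\label{sec:upper}

\subsection{Conditional Gaussian approximation}

\begin{lemma}[Laplace bound]\label{lem:laplace}
Let $B_n\subset\R^d$, with $d$ fixed, be convex sets with diameter tending to
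zero that contain $\{|\xi|\le r_n\}$. Let $F_n$ be symmetric matrices with
eigenvalues bounded above and away from zero. Suppose the third derivatives of
$L_n$ are $O(n)$ on $B_n$, and
\[
|\nabla L_n(0)|\le n\sigma_n,\qquad|\nabla^2L_n(0)+nF_n|\le n\tau_n,
\]
where $\tau_n\to0$ and $\sigma_n+n^{-1/2}=o(r_n)$. Then a law on $B_n$ with
density proportional to $\{1+o(1)\}e^{L_n}$, uniformly, is within $o(1)$ in total
variation of $\cN\{\widehat\xi,(nF_n)^{-1}\}$, where
\[
\widehat\xi=(nF_n)^{-1}\nabla L_n(0)+O(\sigma_n\tau_n+\sigma_n^2).
\]
\end{lemma}

\begin{proof}
On $B_n$ we have $-\nabla^2L_n/n=F_n+o(1)$ uniformly. So $L_n$ is strongly
concave and has a stationary point $\widehat\xi=O(\sigma_n)$. Expanding
$\nabla L_n(\widehat\xi)=0$ at the origin gives the formula. In the variable
$y=n^{1/2}(\xi-\widehat\xi)$, the log density is
$-y^\top\{F_n+o(1)\}y/2+o(1)$ up to a constant, on a set containing a ball of
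diverging radius. Dominated convergence gives the claim.
\end{proof}

\subsection{Full posteriors}
\label{sec:full}

\begin{proof}[Proof of Theorem~\ref{thm:bvm} and
Proposition~\ref{prop:contraction}]
Choose $\epsilon$ with $\epsilon/\epsilon_n\to\infty$ so slowly that it satisfies
the rate condition of the case under consideration. For the proposition we also
reduce $\iota$ and require $(\epsilon/\epsilon_n)^2=o(M_n)$.

\medskip\noindent\textit{Step 1: coordinates.}
For $\beta$ near $\beta^0$, write uniquely
\[
\beta=(1+b)(\beta^0+h),\qquad h^\top\Sigma\beta^0=0 .
\]
The vector $h$ and the direction $\omega$ determine each other. Put
$\xi=(\theta-\theta^0,c-c^0,b,v)$ and $T=W^\top h$, so that
\[
\eta=c+\theta Z+(1+b)(U+T).
\]
The variables $T$, for all $h$, are jointly centred Gaussian and are independent
of $(Z,U,Y)$. By Lemma~\ref{lem:local}, the set
$\cB_1=\{|h|\le\epsilon,\ |\xi|\le\epsilon\}$ has posterior probability tending
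to one. Given $h$, the prior density of $\xi$ on $\{|\xi|\le\epsilon\}$ is
constant up to a uniform factor $1+o(1)$.

Write the log likelihood of one observation as $\lambda(\xi,T)$, suppressing
$(Z,U,Y)$, and put $L_h(\xi)=\sum_i\lambda_i(\xi,T_i)$. Then
$\nabla_\xi\lambda(0,0)=xl'$ and $\E\nabla_\xi^2\lambda(0,0)=-F$.

\medskip\noindent\textit{Step 2: conditioning on the direction.}
Let $\varphi(T)$ be an entry of $\nabla_\xi\lambda(0,T)$ or of
$\nabla_\xi^2\lambda(0,T)$, and put $r_\vartheta=\varphi(T)-\varphi(0)$. On
$\cB_1$ we have $\|r_\vartheta\|_q\le C_q\epsilon$. Since $T$ is centred and
independent of $\varphi'(0)$, we also have $\E r_\vartheta=O(\epsilon^2)$. The
other two terms in \eqref{eq:three} are $O(\epsilon^2)$ by H\"older's inequality.
Lemma~\ref{lem:decouple}(ii) gives
\begin{equation}\label{eq:firstpass}
n^{-1}\sum_i\{\varphi_i(T_i)-\varphi_i(0)\}=O_P(\epsilon n^{-1/2}+\epsilon^2).
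\end{equation}
With $\sigma=n^{-1/2}+\epsilon^2$, it follows that
\[
n^{-1}\nabla L_h(0)=O_P(\sigma),\qquad
n^{-1}\nabla^2L_h(0)+F=O_P(\sigma).
\]
Lemma~\ref{lem:decouple}(i) shows that the supremum of the third derivatives of
$L_h$ over $|\xi|\le\epsilon$ is $O_P(n)$. As $\sigma=o(\epsilon)$,
Lemma~\ref{lem:laplace} applies to the posterior on $\cB_1$ given $h$. This
conditional law of $\xi$ is within $o_P(1)$ in total variation of
\begin{equation}\label{eq:conditional}
\cN\{\widehat\xi_h,(nF)^{-1}\},\qquad
\widehat\xi_h=(nF)^{-1}\nabla L_h(0)+O_P(\sigma^2).
\end{equation}
In particular $|\xi|=O_P(\sigma)$, which proves
Proposition~\ref{prop:contraction}.

Let $G$ be the function with $G(Z,U)=e_1^\top F^{-1}x$, and put
\[
\Psi(z,u,y)=G(z,u)\,l'(c^0+\theta^0z+u,y).
\]
Then $e_1^\top F^{-1}\nabla_\xi\lambda(0,T)=\Psi(Z,U+T,Y)$ and
$\psi=\Psi(Z,U,Y)$. In all three cases of the theorem, $\sigma^2=o(n^{-1/2})$.
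By \eqref{eq:conditional}, and by averaging over $h$, it remains to prove
\begin{equation}\label{eq:goal}
n^{-1}\sum_ir_\vartheta(O_i)=o_P(n^{-1/2}),\qquad
r_\vartheta=\Psi(Z,U+T,Y)-\Psi(Z,U,Y).
\end{equation}
In case (a) this follows from \eqref{eq:firstpass}.

\medskip\noindent\textit{Step 3: two cancellations.}
Let $\Psi_j$ be the $j$th derivative of $\Psi$ in $u$, evaluated at $(Z,U,Y)$. We
claim that in cases (b) and (c),
\begin{equation}\label{eq:cancel}
\E\Psi_2=0,\qquad\E(\Psi_1l')=0 .
\end{equation}
The first identity removes the bias caused by a fixed error in $\omega$. The
second removes the bias caused by fitting $\omega$ to the same data.

The definition of $G$ gives $\E(wGx^\top)=e_1^\top$. Hence $\E(wG)=\E(wGU)=0$.
Also $\E(wG\kappa)=0$, because $\kappa$ is constant in (b) and $\kappa/2$ is a
coordinate of $x$ in (c). For all $z$ and $u$,
\[
\int\Psi(z,u,y)f(y\mid c^0+\theta^0z+u)\,dy=0 .
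\]
Differentiate this once and twice in $u$. Since $l'=w(y-\mu)/\mu'$, we have
$\int l'f'\,dy=w$ and $\int l'f''\,dy=w\kappa$. Therefore
\[
\E(\Psi_1\mid Z,U)=-wG,\qquad\E(\Psi_2+2\Psi_1l'\mid Z,U)=-wG\kappa .
\]
Differentiating the first of these identities in $u$ gives
\[
\E(\Psi_2+\Psi_1l'\mid Z,U)=-\partial_u(wG).
\]
Gaussian integration by parts in $U$ yields
$\E\,\partial_u(wG)=\E(wGU)/\Var U=0$. Thus $\Psi_2+2\Psi_1l'$ and
$\Psi_2+\Psi_1l'$ both have mean zero, which proves \eqref{eq:cancel}.

\medskip\noindent\textit{Step 4: cases \textnormal{(b)} and \textnormal{(c)}.}
Choose $\bar\epsilon$ with $\epsilon\vee n^{-1/4}=o(\bar\epsilon)$ and
$n\bar\epsilon^8\to0$. Then $\sigma=o(\bar\epsilon^2)$. By Step 2,
\[
\cB_2=\{|h|\le\bar\epsilon,\ |\xi|\le\bar\epsilon^2\}
\]
has posterior probability tending to one. The clipped ratio satisfies
\[
\big|g_\vartheta-\log\Lambda_\vartheta-\tfrac12\log^2\Lambda_\vartheta\big|
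\le C|\log\Lambda_\vartheta|^3 .
\]
Uniformly on $\cB_2$, Taylor's formula therefore gives, in every $L^q$,
\begin{align*}
r_\vartheta&=\Psi_1T+\tfrac12\Psi_2T^2+\tfrac16\Psi_3T^3+O(\bar\epsilon^4),\\
g_\vartheta&=l'T+\big[\xi^\top xl'+\tfrac12\{l''+(l')^2\}T^2\big]
+O(\bar\epsilon^3).
\end{align*}
The term in square brackets has order $\bar\epsilon^2$.

Insert these expansions into the three expectations in \eqref{eq:three}, writing
$T'$ for the variable belonging to $\vartheta'$. Every term of order
$\bar\epsilon$ or $\bar\epsilon^3$ has odd total degree in the variables $T$. It
has mean zero, since these variables are jointly symmetric and independent of
$(Z,U,Y)$. The only terms of order $\bar\epsilon^2$ are
\[
\tfrac12\E(\Psi_2)\E(T^2)\qquad\text{and}\qquad\E(\Psi_1l')\E(TT'),
\]
which vanish by \eqref{eq:cancel}. So \eqref{eq:three} holds with
$\rho=C\bar\epsilon^4$. Lemma~\ref{lem:decouple}(ii) bounds the average in
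\eqref{eq:goal} by $O_P(\bar\epsilon n^{-1/2}+\bar\epsilon^4)=o_P(n^{-1/2})$.
\end{proof}

\subsection{Two-stage posterior and coverage}
\label{sec:twostageproof}

\begin{proof}[Proof of Theorem~\ref{thm:twostage}]
For the logit link, $\zeta(\eta,v)=\log\mu_v(\eta)-\log\mu_v(-\eta)$ when
$v\ge0$. Moreover, $|\partial_\eta^j\mu_v|\le C_j\mu_v$ and
$\partial_v\mu_v=\partial_\eta^2\mu_v/2$. Hence the extended function $\zeta$ is
three times continuously differentiable, its derivatives of orders one to three
are bounded for $|v|\le1$, and $\partial_v\zeta(\eta,0)=\kappa(\eta)/2$. For
constant $\kappa$, solving $\mu''=\kappa\mu'$ gives
$\mu_v(\eta)=\mu(\eta+\kappa v/2)$.

By Lemma~\ref{lem:local} and Proposition~\ref{prop:slab}, the first-stage draw
has error $O_P(\tilde\epsilon)$. Condition on the first stage and put
$U'=W^\top\tilde\omega$. Gaussian regression of $U$ on $U'$ gives
\[
U=a^*U'+(v^*)^{1/2}N_0,\qquad
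a^*=a^0+O_P(\tilde\epsilon),\quad v^*=O_P(\tilde\epsilon^2),
\]
where $N_0$ is independent of $(Z,U')$. Therefore
\begin{equation}\label{eq:exactmean}
\E(Y\mid Z,U')=\mu_{v^*}(c^0+\theta^0Z+a^*U').
\end{equation}
The second-stage model thus has exactly the correct conditional mean at a point
$\xi^*$ whose first coordinate is $\theta^0$. This point is
$(\theta^0,c^0,a^*,v^*)$ for the logit link, and
$(\theta^0,c^0+\kappa v^*/2,a^*)$ for constant $\kappa$.

Let $L$ be the second-stage log likelihood, with origin at $\xi^*$ and with $a$
measured in units of $a^0$. Use starred quantities for the logit link. Since $l'$
is proportional to $Y$ minus the fitted mean, each summand of $\nabla L(0)$ is
centred. It differs from $xl'$ by $O_P(\tilde\epsilon)$ in $L^2$. As $m=o(n)$,
Chebyshev's inequality gives
\[
\nabla L(0)=\sum_{i=1}^nx_il_i'+o_P(n^{1/2}).
\]
In the same way $-\nabla^2L(0)/n=F+o_P(1)$, and the third derivatives are
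$O_P(n)$ on the support of the prior. With probability tending to one, this
support contains the ball of radius $\tilde\epsilon^{1/2}/2\gg n^{-1/2}$ around
$\xi^*$. Lemma~\ref{lem:laplace}, with $\sigma_n=O_P(n^{-1/2})$ and
$\tau_n=o_P(1)$, completes the proof.
\end{proof}

\begin{proof}[Proof of Remark~\ref{rem:gamma}]
Put $\tilde Z=A-W^\top\tilde\gamma$. Projecting
$\delta^0+\theta^0\tilde\gamma$ on $\tilde\omega$ gives
\[
\eta^0=c^0+\theta^0\tilde Z+a'U'+W^\top h,\qquad
h^\top\Sigma\tilde\omega=0,\quad|h|+|a'-\tilde a|=O_P(\tilde\epsilon).
\]
Given the first stage, $(\tilde Z,U',W^\top h)$ is Gaussian. We have
$\Cov(U',W^\top h)=0$ and
$\Cov(\tilde Z,W^\top h)=O_P(\tilde\epsilon\tilde\epsilon')$. Regressing
$W^\top h$ on $(\tilde Z,U')$ therefore gives \eqref{eq:exactmean} with
$\tilde Z$ in place of $Z$ and with $\theta^0$ shifted by
$O_P(\tilde\epsilon\tilde\epsilon')=o_P(n^{-1/2})$. Since
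$\tilde\epsilon\ge n^{-1/2}$, we have $\tilde\epsilon'\to0$, so the score still
converges to $xl'$ in $L^2$. The rest of the proof is unchanged.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:coverage}]
Under \eqref{eq:bvm}, the posterior $q$-quantile is
$\widehat\theta+z_q(V/n)^{1/2}+o_P(n^{-1/2})$. The variable $\psi$ is centred,
has variance $V$ bounded away from zero, and has a bounded fourth moment.
Lyapunov's theorem gives the claims along every sequence of parameters. The same
argument applies under \eqref{eq:bvmstar}.
\end{proof}

\section{Proof of the efficiency bound}
\label{sec:lower}

\begin{proof}[Proof of Proposition~\ref{prop:variance}]
The span of $Z,1,U$ equals that of $1,\eta^0,N'$, where $N'$ is a centred
Gaussian variable independent of $\eta^0$. In the inner product weighted by $w$,
the variable $N'$ is orthogonal to every function of $\eta^0$. The projection of
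$\kappa(\eta^0)$ on this span is therefore $k_0+k_1\eta^0$. Its coefficient of
$Z$ is
\[
k_1\theta^0=e_1^\top F^{-1}\E(wx\kappa)=\E(\psi l'\kappa).
\]
For both links $\kappa$ is strictly decreasing, so its weighted covariance with
$\eta^0$ is negative and $k_1<0$. For the logit link $\kappa$ is not affine, so
$d_\kappa>0$. Block inversion of $F_*$ gives the formula.
\end{proof}

Consider either binary model. For $(\theta,c,a,v)$ with $v\ge0$, put
$\eta=c+\theta Z+aW_1$. Let $Q_{\theta,c,a,v}$ be the law of $O$ with the given
design and success probability $\mu_v(\eta)$. Put $s'=s-1$, and let $S$ be a
uniform subset of $\{2,\ldots,p\}$ of size $s'$. Let $\overline P_{\theta,c,a,v}$
be the average over $S$ of the laws of $D$ in the GLM with parameters $\theta$,
$c$ and
\[
\delta=ae_1+(v/s')^{1/2}\sum_{j\in S}e_j .
\]

\begin{lemma}[Weak signals as a random effect]\label{lem:mixture}
Suppose $2\le s\le p^{1/2-\iota}$. Uniformly over $\theta,c,a$ and
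$0\le v\le\iota s\log p/(2n)$,
\[
\big\|\overline P_{\theta,c,a,v}-Q_{\theta,c,a,v}^{\otimes n}\big\|_{\TV}
\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Take two subsets $S,S'$ and put $\varrho=|S\cap S'|/s'$. Under $Q$, the product
of the two corresponding one-observation likelihood ratios has mean
\[
1+\E\,\frac{\Cov\{\mu(\eta+v^{1/2}N_1),\,\mu(\eta+v^{1/2}N_2)\mid\eta\}}
{\mu_v(\eta)\{1-\mu_v(\eta)\}},
\]
where $N_1,N_2$ are standard normal with correlation $\varrho\in[0,1]$. By the
Hermite expansion, the covariance is at most $\varrho$ times the variance. Both
links satisfy $(\mu')^2\le\mu(1-\mu)$. The Gaussian Poincar\'e inequality and
Jensen's inequality therefore bound the variance by $v\mu_v(1-\mu_v)$. The
displayed mean is thus at most $1+\varrho v$.

The overlap $|S\cap S'|$ is hypergeometric. Its moment generating function is
bounded by the corresponding binomial one \citep[Theorem~4]{hoeffding}. Hence
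\[
1+\chi^2\big(\overline P\,\|\,Q^{\otimes n}\big)
\le\E\exp\big(nv|S\cap S'|/s'\big)
\le\exp\Big\{\frac{(s')^2}{p-1}\,e^{nv/s'}\Big\}\le\exp(2p^{-\iota}),
\]
because $nv/s'\le\iota\log p$. The right side tends to one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For (a), write $a=(1+b)a^0$, and let $Q_\xi$ be the law with
$\xi=(\theta-\theta^0,c-c^0,b,v)$. By the smoothness of \eqref{eq:exactlink}
shown in Section~\ref{sec:twostageproof}, this family is locally asymptotically
normal at $\xi=0$, with score $x_*l'$ and information $F_*$.

Put $u=F_*^{-1}e_1/V_*$, so that $u_1=1$ and $u^\top F_*u=V_*^{-1}$. Fix $M$ and
consider
\[
\xi_n(\tau)=n^{-1/2}\big(\tau u+M|u_4|e_4\big),\qquad|\tau|\le M .
\]
The last coordinate is nonnegative and is $O(n^{-1/2})=o(s\log p/n)$. By
Lemma~\ref{lem:mixture}, $Q_{\xi_n(\tau)}^{\otimes n}$ is uniformly within $o(1)$
of a mixture of laws from $\Theta_n^{\rm loc}$. All laws in this mixture have
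$\theta=\theta^0+\tau n^{-1/2}$.

The experiments $\{Q_{\xi_n(\tau)}^{\otimes n}:|\tau|\le M\}$ converge to
$\{\cN(\tau,V_*):|\tau|\le M\}$. By the asymptotic minimax theorem
\citep[Chapter~7]{lecam}, for a bounded lower semicontinuous loss the lower limit
of the maximal risks is at least the minimax risk of the limit experiment. For
the loss $\mathbf 1\{|\cdot|>t\}$, that minimax risk tends to
$2\Phi(-tV_*^{-1/2})$ as $M\to\infty$. This proves (a).

For (b), take $v=\iota s\log p/(2n)$ and
$(\theta,c,a)=(1+v)^{1/2}(\theta^0,c^0,a^0)$. Since
$\mu_v(\eta)=\Phi\{\eta(1+v)^{-1/2}\}$, we have $Q_{\theta,c,a,v}=P_0$ exactly.
By Lemma~\ref{lem:mixture}, $P_0^{\otimes n}$ is within $o(1)$ of
$\overline P_{\theta,c,a,v}$. For large $n$, all components of this mixture lie
in $\Theta_n^{\rm loc}$, and $|\theta-\theta^0|\ge|\theta^0|v/3$. Any estimator
therefore errs by at least $|\theta^0|v/6$ with probability at least $1/2-o(1)$
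under one of the two laws.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:failure}]
The centre of $\Theta_n^{\rm loc}$ is one-sparse and $\log p=o(n^{1/2})$. So
\eqref{eq:bvm} holds under $P_0^{\otimes n}$, by Theorem~\ref{thm:bvm}(a) and
Proposition~\ref{prop:slab}. Fix $\nu>0$ and let $Q_n$ be the $n$-fold product of
$Q_{\theta^0,c^0,a^0,v}$ with $v=\nu n^{-1/2}$. For both links the family is
locally asymptotically normal in $v$, with score $l'\kappa/2$. Hence $Q_n$ is
contiguous to $P_0^{\otimes n}$, and \eqref{eq:bvm} also holds under $Q_n$.

By Le Cam's third lemma and Proposition~\ref{prop:variance},
$n^{1/2}(\widehat\theta-\theta^0)$ converges under $Q_n$ to
$\cN(\nu k_1\theta^0/2,V)$. The coverage under $Q_n$ thus has a limit that tends
to zero as $\nu\to\infty$. By Lemma~\ref{lem:mixture}, this coverage is within
$o(1)$ of an average of coverages over $\Theta_n^{\rm loc}$.
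\end{proof}

\section{Verification of assumptions}
\label{sec:verify}

\begin{proof}[Proof of Proposition~\ref{prop:slab}]
Choose a set $S$ of size $s$ containing the support of $\delta^0$. By
\eqref{eq:size}, it has prior probability at least $p^{-Cs}$. The vector
$\omega^0$ lies on the corresponding sphere, whose span has dimension at most
$s+1$. This sphere is covered by $(3/\epsilon_n)^{s+1}$ congruent caps of radius
$\epsilon_n$, so each cap has mass at least $(\epsilon_n/3)^{s+1}$. Since
$\log n=O(\log p)$, the prior-mass condition holds when the constant in
$\epsilon_n$ is large enough.

For an integer $K'$, supports larger than $K's$ have probability at most
$2(c_+p^{-a_+})^{K's}$. This is below $e^{-Kn\epsilon_n^2}$ when $K'$ is large.
The spheres of the remaining supports are covered by
$p^{K's}(3/\epsilon_n)^{K's+1}\le\exp(C_Kn\epsilon_n^2)$ balls.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:models}]
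Up to terms free of $\eta$, the Gaussian, logistic and Poisson log likelihoods
are $(y\eta-\eta^2/2)/\phi$, $y\eta-\log(1+e^\eta)$ and $y\eta-e^\eta$, where
$\phi$ is the dispersion. The Gamma and negative-binomial log likelihoods are
$-(ye^{-\eta}+\eta)/\phi$ and $y\eta-(y+k)\log(k+e^\eta)$, where $k$ is the size.
Differentiation gives the required bounds.

For the probit link, $l=\log\Phi(\pm\eta)$. The ratio $H=\Phi'/\Phi$ satisfies
$H'=-H(\eta+H)$ and $0<H\le1+|\eta|$, so all its derivatives grow at most
polynomially. In each model, the even moments of $Y$ are bounded by polynomials
in $|\mu(\eta)|$, which gives the moment condition.
\end{proof}

\end{document}
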